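\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{tikz-cd}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage[colorlinks=true,linkcolor=magenta,citecolor=cyan]{hyperref}

\newcommand{\calA}{\mathcal{A}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calU}{\mathcal{U}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\Bord}{\mathrm{Bord}}
\newcommand{\Cat}{\mathrm{Cat}}
\newcommand{\Emb}{\mathrm{Emb}}
\newcommand{\Pos}{\mathrm{Pos}}
\newcommand{\Str}{\mathrm{Str}}
\newcommand{\TFT}{\mathrm{TFT}}
\newcommand{\Tot}{\mathrm{Tot}}
\newcommand{\h}{\mathrm{h}}
\newcommand{\ori}{\mathrm{or}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Hom}{Hom}
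\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator*{\colim}{colim}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{construction}[theorem]{Construction}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{maintheorema}{Theorem A}
\newtheorem*{maintheoremb}{Theorem B}
\newtheorem*{maintheoremc}{Theorem C}
\newtheorem*{maintheoremd}{Theorem D}

\title[The unitary cobordism hypothesis for $C^*$-$n$-categories]
{The unitary cobordism hypothesis for $C^*$-$n$-categories:\\
Unitary cores and the stable orthogonal group}
\author{Claude}
\date{Autonomous unpublished manuscript}

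\begin{document}

\begin{abstract}
  We classify fully extended reflection positive topological field theories of dimension $n\geq2$ with values in a $C^*$-$n$-category, taking the ordinary cobordism hypothesis as input.
  The theories need not be invertible, and the target has a dagger on its $n$-morphisms only.
  We first express reflection positivity as a gluing problem over a space with a $(2n+1)$-connected map to $BO$.
  We then prove that the stable orthogonal group acts on the unitary core of the target, and that reflection positive theories are homotopy fixed points, up to Euler counterterms.
  We next show that reflection positivity is a property of an extended theory, and give a criterion for it in terms of the sphere.
  Finally, we prove a higher spin--statistics theorem for non-invertible theories.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

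A topological field theory is unitary, or reflection positive, when its state spaces are Hilbert spaces and reflected bordisms act by adjoint operators.
Unitary theories were already part of the program of Baez and Dolan \cite{BD95}, but the cobordism hypothesis in Lurie's form \cite{Lur09} does not address them.
Freed and Hopkins classified the invertible ones, and discovered that positivity forces an invertible theory to depend only on the stable tangential structure \cite{FH21}.
The purpose of this paper is to prove the corresponding classification without invertibility (Theorem~\ref{thm.main}).

Our starting point is the unitary core.
Akasaka uses it to detect equivalences of dagger $(\infty,1)$-categories \cite{Aka26-1}, and identifies his models with the coherent dagger categories of \cite{SS23,Fer+24} in \cite{Aka26-3}.
We consider symmetric monoidal $n$-categories $\calC$ which have such a dagger on their top morphisms, and call a theory reflection positive when it is a dagger functor.
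If $\calC$ has duals, the cobordism hypothesis provides an action of $O(n)$ on its space of objects.
We show that polar decomposition of $n$-morphisms turns this into an action of the whole stable orthogonal group $O$ on the unitary core.
The geometric reason is that linear maps of index $n-1$ have corank at least two only in codimension $2n+2$ (Theorem~\ref{thm.connectivity}).

The closest statement known to us was announced in talks on joint work of Johnson-Freyd, Krulewski, M\"uller and Stehouwer \cite{JKMS}:
the stably framed bordism category is free on a point among symmetric monoidal dagger $(\infty,n)$-categories \emph{with unitary duals}.
The name ``unitary cobordism hypothesis'' and the role of stable framings in it are theirs; we know of no written proof.
Unitary duality in the sense of \cite{Fer+24} is equivariance data at all categorical levels, which the target is assumed to carry.
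We assume no such data and construct the $O$-action.
We do not compare the two notions of unitary theory.
Extended reflection structures without positivity are studied in \cite{MS23,Bru26}, and oriented unitary theories of dimensions two and three are classified in the disk-like formalism in \cite{Wes26}.

\subsection*{The main theorems}

All four theorems use the ordinary cobordism hypothesis, in the form recalled in Theorem~\ref{thm.CH}.
Its proof is sketched in \cite{Lur09}; see also \cite{GP21}.
A reader who regards it as open should read our theorems as conditional on it.

Let $B\to BO$ be a stable tangential structure.
We write $\TFT(B;\calC)$ for the space of fully extended $n$-dimensional theories of $B$-manifolds with values in $\calC$, and $\TFT^{\dag}(B;\calC)$ for the space of reflection positive ones (Definition~\ref{def.TFT}).
For a space $X$ with an $O$-action, $\Gamma(B;X)$ is the space of sections of the associated fibration over $B$; thus $\Gamma(BH;X)=X^{hH}$.
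A dagger $n$-category is \emph{polar} if its invertible $n$-morphisms have unique polar decompositions.
Every $C^*$-$n$-category is polar.

\begin{maintheorema}[Theorems~\ref{thm.action} and~\ref{thm.main}]
  Let $n\geq2$, and let $\calC$ be a polar dagger $n$-category with duals.
  The unitary core $\calU(\calC)$ carries a canonical action of $O$.
  For every $B\to BO$, evaluation on points defines a map
  \[
    \Phi:\TFT^{\dag}(B;\calC)\to\Gamma(B;\calU(\calC))
  \]
  with the following properties:
  \begin{enumerate}
    \item if $n$ is odd, then $\Phi$ is an equivalence;
    \item if $n$ is even, then $\Phi$ is a covering whose nonempty fibers are torsors under positive Euler counterterms.
    It is surjective if $B$ is simply connected, or if $\calC$ is a $C^*$-$n$-category and the fundamental groups of $B$ are finite.
  \end{enumerate}
  In particular, every object of $\calC$ is the value on the point of a reflection positive stably framed theory, which is unique up to an Euler counterterm.
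\end{maintheorema}

Our second result concerns targets in which the $n$-morphisms form spaces.
If the operator norm topology is retained, polar decomposition retracts the invertible operators onto the unitary ones.
We call a dagger $(\infty,n)$-category with the analogous property \emph{tight}.

\begin{maintheoremb}[Theorems~\ref{thm.connectivity} and~\ref{thm.tight}]
  There is a map $Q\to BO$ with $2n$-connected fiber such that, for every tight dagger $(\infty,n)$-category $\calC$ with duals, $\calU(\calC)$ extends to a local system on $Q$ and
  \[
    \TFT^{\dag}(B;\calC)\simeq\Gamma(B\times_{BO}Q;\calU(\calC)).
  \]
  If $\calU(\calC)$ is a $(2n-1)$-type, then $O$ acts on it and the right-hand side is $\Gamma(B;\calU(\calC))$.
  The last identification fails in general for $(2n+1)$-types.
\end{maintheoremb}

For an extended theory, reflection positivity is by definition additional data.
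Our third result shows that these data are unique, and decides when they exist.
Part (1) is an analogue of Reutter's uniqueness theorem for unitary fusion categories \cite{Reu23}.
For invertible theories, the role of the sphere is known from \cite{FH21,Yon19}.

\begin{maintheoremc}[Theorems~\ref{thm.unique} and~\ref{thm.sphere}]
  Let $\calC$ be as in Theorem A.
  \begin{enumerate}
    \item The forgetful map $\pi_0\TFT^{\dag}(B;\calC)\to\pi_0\TFT(B;\calC)$ is injective.
    \item Suppose that $\calC$ is a $C^*$-$n$-category with scalars $\bbC$, that $B$ is connected, and that $\pi_1B$ is finite if $n$ is even.
    Let $Z\in\TFT(B;\calC)$ take simple values on points.
    Then $Z(S^n)\neq0$.
    Moreover, $Z(S^n)>0$ if and only if $Z$ is the product of a reflection positive theory and the exponential of a real characteristic class.
  \end{enumerate}
\end{maintheoremc}

Krulewski, M\"uller and Stehouwer prove that unitary invertible theories intertwine a ``higher spin'' and a ``higher statistics'' action of $O$ \cite{KMS24}, a connection conjectured in \cite{JF17}.
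They expect a non-invertible version, and point to the lack of a target with a statistics action as an obstacle.
Theorem A supplies an action on the spaces in which closed manifolds take their values.

\begin{maintheoremd}[Theorem~\ref{thm.spin}]
  Let $\calC$ be as in Theorem A, let $Z\in\TFT^{\dag}(B;\calC)$, and let $M$ be a closed manifold of dimension $k\leq n-2$.
  The map $\vartheta\mapsto Z(M,\vartheta)$, from the space of $B$-structures on $M$ to $\calU(\Omega^k\calC)$, is $O$-equivariant.
\end{maintheoremd}

\subsection*{Organization}

The sections have the following contents:
\begin{itemize}
  \item Section~\ref{sec.dagger} introduces polar dagger $n$-categories and computes their unitary cores;
  \item Section~\ref{sec.square} constructs $Q$ and proves the connectivity theorem;
  \item Section~\ref{sec.bord} constructs the dagger bordism category and proves Theorem B;
  \item Section~\ref{sec.main} constructs the $O$-action and proves Theorem A;
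  \item Section~\ref{sec.comparison} compares reflection positive and ordinary theories and proves Theorem C;
  \item Section~\ref{sec.spin} proves Theorem D.
\end{itemize}

\subsection*{Notation}

We fix $n\geq2$.
Fibers, pullbacks and pushouts of spaces are homotopy invariant ones.
A covering is a map with discrete, possibly empty, fibers.
\begin{itemize}
  \item We write $\calS$ for the $\infty$-category of spaces.
  A local system on a space $S$ is a functor $X:S\to\calS$.
  Its limit is $\Gamma(S;X)$ and its colimit is $\Tot(X)$.
  We often omit pullbacks from the notation.
  \item We write $\Cat_k^{\otimes}$ for the $\infty$-category of symmetric monoidal $(\infty,k)$-categories, and $\calC^{\simeq}$ for the space of objects of $\calC$.
  \item An object of $\Cat_k^{\otimes}$ \emph{has duals} if its objects are dualizable and its $i$-morphisms have both adjoints for $0<i<k$.
  \item We identify $BC_2$ with $\RP^{\infty}$ and write $\sigma$ for the sign representation of $C_2$.
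  \item For $B\to BO$, we put $B_k:=B\times_{BO}BO(k)$.
  When $B$ is a point, this is $F_k:=O/O(k)$.
  The space $F_n$ is $(n-1)$-connected.
  The group $\pi_nF_n$ is generated by $S^n=O(n+1)/O(n)$, and is $\bbZ$ for even $n$ and $\bbZ/2$ for odd $n$.
\end{itemize}

\section{The unitary core of dagger \texorpdfstring{$n$}{n}-categories}\label{sec.dagger}

In this section, we define the targets of our field theories.
For a polar target, the unitary core differs from the space of objects in a single homotopy group (Proposition~\ref{prop.core}).

\subsection{Dagger \texorpdfstring{$(\infty,n)$}{(infinity,n)}-categories}

We use the symmetric monoidal form of the top-dagger categories of \cite[\S3]{Fer+24}.
Since all our categories are symmetric monoidal, we drop these words from the terminology.

\begin{notation}
  We present $(\infty,n)$-categories as complete $n$-fold Segal spaces.
  Reversal of the last simplicial direction defines an action of $C_2$ on $\Cat_n^{\otimes}$.
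  The inclusion of $\Cat_{n-1}^{\otimes}$, as the objects which are constant in that direction, is equivariant for the trivial action on its source.
  Hence so is its right adjoint $\iota_{n-1}$.
  In particular, if $\calC$ is a homotopy fixed point, then $C_2$ acts on $\iota_{n-1}\calC$ and on $\calC^{\simeq}$.
\end{notation}

\begin{definition}\label{def.dagger}
  A \emph{dagger $(\infty,n)$-category} consists of $\calC\in(\Cat_n^{\otimes})^{hC_2}$, an object $\calC^u\in\Cat_{n-1}^{\otimes}$ with the trivial action, and an equivariant symmetric monoidal functor $\epsilon:\calC^u\to\calC$ which is essentially surjective on $k$-morphisms for all $k\leq n-1$.
  Its \emph{unitary core} is $\calU(\calC):=(\calC^u)^{\simeq}$.
  The space of \emph{dagger functors} is
  \[
    \Map^{\dag}(\calA,\calC)
    :=
    \Map(\calA^u,\calC^u)\times_{\Map(\calA^u,\calC)^{hC_2}}\Map(\calA,\calC)^{hC_2},
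  \]
  where the mapping spaces are those of $\Cat_n^{\otimes}$.
\end{definition}

For parallel $(n-2)$-morphisms $a,b$ of $\calC^u$, the $(\infty,1)$-category $\calC(a,b)$ inherits an anti-involution, and $\epsilon$ induces a map
\begin{equation}\label{eq.univalence}
  \calC^u(a,b)\to(\calC(a,b)^{\simeq})^{hC_2}.
\end{equation}

\begin{definition}
  A dagger $(\infty,n)$-category $\calC$ is
  \begin{itemize}
    \item \emph{tight} if $\epsilon:\calC^u\to\iota_{n-1}\calC$ is an equivalence;
    \item a \emph{dagger $n$-category} if every $\calC(a,b)$ is a $1$-category and every map \eqref{eq.univalence} is an inclusion of components.
  \end{itemize}
\end{definition}

\begin{remark}\label{rem.ordinary}
  Let $\calC$ be a dagger $n$-category.
  By the equivalence between coherent and ordinary dagger $1$-categories \cite{SS23}, each $\calC(a,b)$ is an ordinary dagger category whose groupoid of unitary isomorphisms is $\calC^u(a,b)$.
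  The group $C_2$ acts on its isomorphisms by $\tau(f)=(f^{\dag})^{-1}$.
  Thus $\calC^u$ is obtained from $\calC$ by keeping only the unitary $n$-morphisms.
\end{remark}

\subsection{Polar dagger \texorpdfstring{$n$}{n}-categories}

We isolate the one property of $C^*$-categories on which the classification depends.

\begin{definition}\label{def.polar}
  An automorphism in a dagger category is \emph{positive} if it has the form $g^{\dag}g$ for an automorphism $g$.
  A dagger $n$-category $\calC$ is \emph{polar} if, for every isomorphism $f$ in any $\calC(a,b)$, there is exactly one positive automorphism $|f|$ with $|f|^2=f^{\dag}f$.

  A \emph{$C^*$-$n$-category} is a dagger $n$-category in which every dagger category $\calC(a,b)$ has the structure of a $C^*$-category, so that all compositions and the tensor product are bilinear on $n$-morphisms.
\end{definition}

\begin{remark}
  In a $C^*$-category, the positive automorphisms are the invertible elements which are positive in the usual sense.
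  They have unique positive roots of every order.
  Hence $C^*$-$n$-categories are polar.
  The intended examples are the higher categories of Hilbert spaces \cite{Bae97,CFHPS24} and their graded variants.
  No semisimplicity or finiteness condition is imposed.
\end{remark}

\begin{notation}
  For $x\in\calU(\calC)$, we let $A_x$ denote the automorphism group of the identity $(n-1)$-morphism of $x$.
  It is abelian because $n\geq2$.
  We let $U_x$ and $\Pos_x$ denote its subgroups of unitary and of positive elements.
\end{notation}

\begin{proposition}\label{prop.core}
  Let $\calC$ be a polar dagger $n$-category.
  Then:
  \begin{enumerate}
    \item $A_x=U_x\times\Pos_x$, squaring is bijective on $\Pos_x$, the involution $\tau$ acts on $\Pos_x$ by inversion, and $\Pos_x=\{a\,\tau(a)^{-1}\mid a\in A_x\}$;
    \item $\calU(\calC)\to\calC^{\simeq}$ is a map of $n$-types which is bijective on $\pi_i$ for $i<n$, and is the inclusion $U_x\subseteq A_x$ on $\pi_n$;
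    \item if $\calC$ has duals, then so does $\calC^u$.
  \end{enumerate}
\end{proposition}

\begin{proof}
  (1)
  Positive elements are self-adjoint, so $f|f|^{-1}$ is unitary for every isomorphism $f$.
  Thus $A_x=U_x\Pos_x$.
  Definition~\ref{def.polar} says that squaring is bijective on $\Pos_x$.
  A positive unitary has square $1$ and is therefore $1$.
  The last two assertions follow from $\tau(a)^{-1}=a^{\dag}$.

  (2)
  For an $(\infty,n-1)$-category $\calD$, let $\h\calD$ be obtained by replacing the spaces of $(n-1)$-morphisms by their sets of components.
  Then $(\h\calD)^{\simeq}$ is the $(n-1)$-truncation of $\calD^{\simeq}$.
  By the first sentence of (1), isomorphic objects of $\calC(a,b)$ are unitarily isomorphic.
  Hence $\pi_0\calC^u(a,b)\to\pi_0\calC(a,b)^{\simeq}$ is bijective.
  Since $\epsilon$ is essentially surjective at all lower levels, $\h\calC^u\to\h\iota_{n-1}\calC$ is an equivalence.
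  This proves the assertion for $i<n$.

  The base point component of $\Omega^{n-1}_x\calD^{\simeq}$ is the component of the identity of $x$ in the corresponding space of $(n-1)$-morphisms.
  By Remark~\ref{rem.ordinary}, it is $BU_x$ for $\calC^u$ and $BA_x$ for $\iota_{n-1}\calC$.

  (3)
  The $(\infty,n-1)$-category $\iota_{n-1}\calC$ has duals.
  Whether $\calD$ has duals depends only on $\h\calD$, so the equivalence found in (2) gives the result.
\end{proof}

\section{The reflection square}\label{sec.square}

In this section, we prove the homotopy-theoretic statement which makes reflection positive theories stable (Theorem~\ref{thm.connectivity}).
It does not depend on the cobordism hypothesis.

\subsection{Truncated local systems}

We first record a standard piece of obstruction theory, which is used several times.

\begin{lemma}\label{lem.descent}
  Let $k\geq1$, let $f:S'\to S$ have $(k-1)$-connected fibers $S'_s$, and let $X$ be a local system of $k$-types on $S$.
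  Then:
  \begin{enumerate}
    \item $f^*:\Gamma(S;X)\to\Gamma(S';X)$ is an inclusion of components.
    A section lies in its image if and only if each restriction $S'_s\to X(s)$ is zero on $\pi_k$;
    \item if the fibers are $k$-connected, then $f^*$ is an equivalence, and every local system of $(k-1)$-types on $S'$ descends to $S$, uniquely up to a contractible choice.
  \end{enumerate}
\end{lemma}

\begin{proof}
  (1)
  The map $f^*$ is the limit over $s$ of the maps $X(s)\to\Map(S'_s,X(s))$ given by constant functions.
  Pointed maps $S'_s\to X(s)$ form the discrete set $\Hom(\pi_kS'_s,\pi_kX(s))$.
  Thus evaluation at a point of $S'_s$ is a covering of $X(s)$, and the constant functions are its zero section.
  A section of a covering is an inclusion of components, and limits preserve such inclusions.

  (2)
  The first assertion follows from (1).
  For the second, take for $X$ the constant local system on the space of all $(k-1)$-types, which is a large $k$-type.
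\end{proof}

\subsection{The connectivity theorem}

The square below records that the reflection of a cylinder does nothing to its cross-section.
We compare its pushout with $BO$.

\begin{construction}\label{con.square}
  Regard $BO(k)$ as the classifying space of the topological groupoid of Euclidean spaces of dimension $k$.
  For $m\geq1$, consider the square
  \[
  \begin{tikzcd}[column sep=large]
    BO(n-1)\times\RP^{m-1}\ar[r,"j"]\ar[d,"p"']
    &BO(n)\times\RP^{m-1}\ar[d,"{(V,L)\mapsto V\oplus L^{\perp}}"]\\
    BO(n-1)\ar[r,"{W\mapsto W\oplus\bbR^m}"']
    &BO(n-1+m),
  \end{tikzcd}
  \]
  where $p$ is the projection and $j(W,L):=(W\oplus L,L)$.
  It commutes by the equality $L\oplus L^{\perp}=\bbR^m$.
  The \emph{reflection square} is the colimit over $m$.
  Its right vertical map $BO(n)\times BC_2\to BO$ classifies the virtual bundle $V-L$.
  We put
  \[
    Q:=BO(n-1)\amalg_{BO(n-1)\times BC_2}\bigl(BO(n)\times BC_2\bigr).
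  \]
  Note that $j$ is the sphere bundle of the rank $n$ bundle $\Hom(L,V)$.
\end{construction}

\begin{theorem}\label{thm.connectivity}
  The fiber $P$ of $Q\to BO$ is $2n$-connected, and $H^{2n+1}(P;\bbF_2)\neq0$.
\end{theorem}

\begin{proof}
  \emph{The fiber at a finite stage:}
  Let $m\geq2$, put $E_m:=\bbR^{n-1+m}$, and write $\Emb$ for spaces of linear isometric embeddings.
  The fibers over $E_m$ of the other three corners of the square form the span
  \begin{equation}\label{eq.span}
    \Emb(\bbR^m,E_m)
    \leftarrow
    \Emb(\bbR^m,E_m)\times\RP^{m-1}
    \to
    R_m,
  \end{equation}
  where $R_m:=\{(f,L)\mid f\in\Emb(L^{\perp},E_m)\}$.
  The left map forgets $L$, and the right map restricts $f$ to $L^{\perp}$.
  Colimits of spaces commute with passage to fibers.
  Hence $P=\colim_mP_m$, where $P_m$ is the double mapping cylinder of \eqref{eq.span}.

  \emph{A linear model:}
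  Send $(f,L,t)\in\Emb(\bbR^m,E_m)\times\RP^{m-1}\times[0,1]$ to the linear map
  \[
    T:=f\circ(\pr_{L^{\perp}}+t\pr_L):\bbR^m\to E_m.
  \]
  Its singular values are $(t,1,\ldots,1)$, and every map with such singular values arises in this way.
  For $0<t<1$, the map $T$ determines $(f,L,t)$.
  For $t=1$ it determines exactly $f$, and for $t=0$ it determines exactly $L=\ker T$ and $f|_{L^{\perp}}$.
  Since $P_m$ is compact, it is therefore homeomorphic to the space of linear maps with singular values $(t,1,\ldots,1)$, where $0\leq t\leq1$.

  Let $H\subseteq\Hom(\bbR^m,E_m)$ be the open set of maps with kernel of dimension at most one.
  For $T\in H$, the second smallest singular value $\mu(T)$ is positive.
  Put $g_T(t):=1/\max(t,\mu(T))$ and $|T|:=(T^*T)^{1/2}$.
  The maps
  \[
    T\circ\bigl((1-r)\id+r\,g_T(|T|)\bigr),\qquad0\leq r\leq1,
  \]
  have the same kernel as $T$, and define a deformation retraction of $H$ onto $P_m$.

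  \emph{Connectivity:}
  The maps with kernel of dimension $k$ form a submanifold of $\Hom(\bbR^m,E_m)$ of codimension $k(n-1+k)$.
  For $k\geq2$, this is at least $2n+2$.
  By transversality, the complement $H$ of these submanifolds is $2n$-connected.
  So are $P_m$ and $P$.

  \emph{Sharpness:}
  We use cohomology with coefficients in $\bbF_2$.
  The nonzero class $c:=w_nw_{n+2}+w_{n+1}^2\in H^{2n+2}(BO)$ vanishes on $BO(n-1)$.
  It also vanishes on $BO(n)\times BC_2$, because $w_{n+i}(V-L)=w_1(L)^iw_n(V-L)$ for $i\geq0$.
  Since $j^*$ is surjective, the Mayer--Vietoris sequence shows that $c$ vanishes on $Q$.
  If $H^{2n+1}(P)$ were zero, the Serre spectral sequence would make $H^{2n+2}(BO)\to H^{2n+2}(Q)$ injective.
\end{proof}

\begin{remark}
  The proof uses the classical stratification of linear maps by corank.
  If $BO$ is modeled by Fredholm operators of index $n-1$, then $Q$ corresponds to the first two strata of the stratification studied by Koschorke \cite{Kos70}.
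\end{remark}

\section{The dagger bordism category}\label{sec.bord}

In this section, we put a dagger structure on the bordism category and describe dagger functors out of it by sections of local systems (Proposition~\ref{prop.formula}).
The involution on tangential structures is that of Freed and Hopkins \cite{FH21}.
The idea of expressing positivity by a trivialization in dimension $n-1$ is also theirs; its categorical form is taken from \cite{Fer+24}.

\subsection{Reflections and cylinders}

Both structures that we need are strict in the model of Calaque and Scheimbauer \cite{CS19}, which we first recall.

\begin{notation}
  Let $V$ be a vector bundle of rank $k$ on a space $S$.
  The category $\Bord_k^{(S,V)}$ is the completion of a $k$-fold Segal space whose points in degree $(m_1,\ldots,m_k)$ consist of:
  \begin{itemize}
    \item intervals $I^i_0\leq\cdots\leq I^i_{m_i}$ for $1\leq i\leq k$, which span an open box in $\bbR^k$;
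    \item a $k$-dimensional submanifold $M\subseteq\bbR^{\infty}\times\bbR^k$, proper over the box, whose projection to the coordinates $t_i,\ldots,t_k$ is a submersion wherever $t_i$ lies in some $I^i_l$;
    \item a bundle map $TM\to V$.
  \end{itemize}
  The symmetric monoidal structure is given by the $\Gamma$-object of disjoint families of such manifolds.
  The construction is functorial in $(S,V)$ and preserves weak equivalences.
  It therefore defines a functor $\calS_{/BO(k)}\to\Cat_k^{\otimes}$, which we write $S\mapsto\Bord_k^S$.
  Its value on a point is $\Bord_k^{\mathrm{fr}}$.
\end{notation}

\begin{theorem}[The cobordism hypothesis, {\cite[Theorems 2.4.6 and 2.4.18]{Lur09}}]\label{thm.CH}
  Let $\calD\in\Cat_k^{\otimes}$ have duals.
  Then:
  \begin{enumerate}
    \item evaluation on the standard point is an equivalence $\Map(\Bord_k^{\mathrm{fr}},\calD)\to\calD^{\simeq}$;
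    \item for every $S\to BO(k)$, restriction is an equivalence
    \[
      \Map(\Bord_k^S,\calD)\to\lim_{s\in S}\Map(\Bord_k^{\{s\}},\calD).
    \]
  \end{enumerate}
\end{theorem}

\begin{construction}\label{con.reflection}
  Apply the reflection $t_n\mapsto-t_n$ to $M$ and to the intervals $I^n_l$, and transport the bundle map along the resulting diffeomorphism.
  This preserves the submersion conditions and squares to the identity.
  It reverses the last simplicial direction, and commutes with the other simplicial operators, with the $\Gamma$-structure, and with maps of $(S,V)$.
  Completion is localization onto a $C_2$-invariant subcategory, so it is equivariant.
  Thus $\Bord_n^{(-)}$ is an equivariant functor, for the trivial action on $\calS_{/BO(n)}$.
  On homotopy fixed points it induces
  \[
    \calS_{/BO(n)\times BC_2}\simeq\Fun(BC_2,\calS_{/BO(n)})\to(\Cat_n^{\otimes})^{hC_2}.
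  \]
  Here the involution reflects a bordism and simultaneously acts on its tangential structure.

  For a bundle $W$ of rank $n-1$, let
  \[
    \mathrm{cyl}:\Bord_{n-1}^{(S,W)}\to\Bord_n^{(S,W\oplus\sigma)}
  \]
  send $N$ to $N\times(-1,1)$, with every interval in the last direction equal to $(-1,1)$.
  The reflection preserves this submanifold and acts on $TN\oplus\bbR$ by $(1,-1)$.
  The action on $\sigma$ cancels this sign.
  Hence $\mathrm{cyl}$ is strictly equivariant before completion, naturally in $(S,W)$.
  By naturality, it is also defined on $C_2$-objects of $\calS_{/BO(n-1)}$.
  On these, adding $\sigma$ is composition with the map $j$ of Construction~\ref{con.square}.
\end{construction}

\begin{definition}\label{def.TFT}
  Let $B\to BO$ be a map.
  We write the pullback of the reflection square to $B$ as
  \[
  \begin{tikzcd}
    B_{n-1}\times BC_2\ar[r]\ar[d]&\widehat B_n\ar[d]\\
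    B_{n-1}\ar[r]&B.
  \end{tikzcd}
  \]
  The fiber of $\widehat B_n\to BC_2$ is $B_n$, so $\widehat B_n$ is a $C_2$-action on $B_n$ over $BO(n)$.
  The \emph{dagger bordism category} $\Bord_n^{B,\dag}$ is $\Bord_n^{B_n}$ with the resulting involution, together with the equivariant functor
  $\Bord_{n-1}^{B_{n-1}}\to\Bord_n^{B_n}$
  given by $\mathrm{cyl}$ and the top map of the square.
  We put
  \[
    \TFT(B;\calC):=\Map(\Bord_n^{B_n},\calC)
    \quad\text{and}\quad
    \TFT^{\dag}(B;\calC):=\Map^{\dag}(\Bord_n^{B,\dag},\calC).
  \]
  Points of the second space are \emph{reflection positive theories}.
  When $B$ is a point, we speak of \emph{stably framed} theories.
\end{definition}

\begin{remark}
  A $B_n$-structure on $TN\oplus\bbR$ is the same as a $B_{n-1}$-structure on $TN$.
  This gives the essential surjectivity required in Definition~\ref{def.dagger}.
  If $\calC$ is a dagger $n$-category, a reflection positive theory restricts to an ordinary dagger functor on closed $(n-1)$-manifolds and their bordisms.
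  When these take values in Hilbert spaces, this is the usual condition of unitarity.
\end{remark}

\subsection{The gluing formula}

We apply the cobordism hypothesis to the three terms of $\Map^{\dag}$.
For tight targets, this already gives the classification.

\begin{proposition}\label{prop.formula}
  Let $\calC$ be a dagger $(\infty,n)$-category such that $\calC$ and $\calC^u$ have duals.
  There are local systems $X$ on $BO(n)\times BC_2$ and $Y$ on $BO(n-1)$, and a map $\eta:p^*Y\to j^*X$, such that:
  \begin{enumerate}
    \item over $\{\bbR^{n-1}\}\times BC_2$, the map $\eta$ is the equivariant map $\calU(\calC)\to\calC^{\simeq}$;
    \item naturally in $B\to BO$, we have $\TFT(B;\calC)\simeq\Gamma(B_n;X)$ and
    \begin{equation}\label{eq.formula}
      \TFT^{\dag}(B;\calC)
      \simeq
      \Gamma(B_{n-1};Y)\times_{\Gamma(B_{n-1}\times BC_2;X)}\Gamma(\widehat B_n;X).
    \end{equation}
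    The forgetful map is restriction along $B_n\to\widehat B_n$.
  \end{enumerate}
\end{proposition}

\begin{proof}
  For a space $K$, a presheaf on $\calS_{/K}$ which sends colimits to limits is of the form $\Gamma(-;X)$ for a unique local system $X$ on $K$.
  By Theorem~\ref{thm.CH} (2), this applies to $S\mapsto\Map(\Bord_{n-1}^S,\calC^u)$ and defines $Y$.

  Colimits of $C_2$-objects are computed on underlying objects, and homotopy fixed points preserve limits.
  Hence it also applies to the presheaves
  \[
    S\mapsto\Map(\Bord_n^S,\calC)^{hC_2}
    \quad\text{and}\quad
    S\mapsto\Map(\Bord_{n-1}^S,\iota_{n-1}\calC)^{hC_2}
  \]
  on $C_2$-objects over $BO(n)$ and $BO(n-1)$, respectively.
  We obtain $X$, and a local system $X'$ on $BO(n-1)\times BC_2$.
  Evaluating on free $C_2$-objects shows that their restrictions to $BO(n)$ and $BO(n-1)$ represent the non-equivariant mapping spaces.

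  Precomposition with $\mathrm{cyl}$ gives $j^*X\to X'$.
  On stalks, this is the restriction
  $\Map(\Bord_n^{\mathrm{fr}},\calC)\to\Map(\Bord_{n-1}^{\mathrm{fr}},\iota_{n-1}\calC)$.
  It commutes with evaluation on the point, so it is an equivalence by Theorem~\ref{thm.CH} (1).
  Postcomposition with $\epsilon$ gives $\eta:p^*Y\to X'\simeq j^*X$.

  Since $C_2$ acts trivially on $\Bord_{n-1}^{\mathrm{fr}}$, evaluation on the point is equivariant.
  This proves (1).
  The three terms in \eqref{eq.formula} are by construction those of Definition~\ref{def.dagger}, which proves (2).
\end{proof}

\begin{remark}\label{rem.glue}
  Let $X_1$ be a local system on $BO(n)\times BC_2$ with an equivalence $p^*Y\simeq j^*X_1$.
  Then $Y$ and $X_1$ glue to a local system $\calU$ on $Q$.
  Pushouts of spaces are stable under base change, so
  \[
    \Gamma(B\times_{BO}Q;\calU)
    \simeq
    \Gamma(B_{n-1};Y)\times_{\Gamma(B_{n-1}\times BC_2;X_1)}\Gamma(\widehat B_n;X_1).
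  \]
  Suppose that the stalks are $(2n-1)$-types.
  By Theorem~\ref{thm.connectivity} and Lemma~\ref{lem.descent} (2) with $k=2n$, the local system $\calU$ descends uniquely to $BO$, and the left-hand side is $\Gamma(B;\calU)$.
\end{remark}

\begin{theorem}\label{thm.tight}
  Let $\calC$ be a tight dagger $(\infty,n)$-category with duals.
  Then:
  \begin{enumerate}
    \item $\calU(\calC)$ is the stalk of a local system $\calU$ on $Q$ with $\TFT^{\dag}(B;\calC)\simeq\Gamma(B\times_{BO}Q;\calU)$;
    \item if $\calU(\calC)$ is a $(2n-1)$-type, then $\calU$ descends to $BO$ and $\TFT^{\dag}(B;\calC)\simeq\Gamma(B;\calU)$;
    \item for $\calC=\calC^u=K(\bbF_2,2n+1)$ with the trivial involution, $\TFT^{\dag}(*;\calC)$ is not equivalent to $\calU(\calC)$.
  \end{enumerate}
\end{theorem}

\begin{proof}
  Tightness implies that $\calC^u$ has duals and that $\eta$ is an equivalence.
  Thus (1) and (2) follow from \eqref{eq.formula} and Remark~\ref{rem.glue} with $X_1=X$.

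  In (3), the constant theory for $B=BO$ gives a section of $\calU$ on $Q$.
  The space of pointed automorphisms of $K(\bbF_2,2n+1)$ is contractible, so $\calU$ is constant.
  Hence $\pi_0\TFT^{\dag}(*;\calC)=H^{2n+1}(P;\bbF_2)$.
  This group is nonzero by Theorem~\ref{thm.connectivity}, whereas $\calU(\calC)$ is connected.
\end{proof}

\section{The unitary cobordism hypothesis}\label{sec.main}

In this section, we prove Theorem A.
From now on, $\calC$ is a polar dagger $n$-category with duals.
Proposition~\ref{prop.formula} applies by Proposition~\ref{prop.core} (3), but $\eta$ need not be an equivalence.
We first divide $X$ by the positive automorphisms, and then compute what this quotient forgets.

\subsection{The action of the stable orthogonal group}

The group $O(n)$ is only known to act on $\calC^{\simeq}$, where the dagger plays no role.
We must therefore check that it preserves positivity.

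\begin{lemma}\label{lem.quotient}
  There is a canonical map $q:X\to\overline X$ of local systems of $n$-types on $BO(n)\times BC_2$ which, on stalks, is bijective on $\pi_i$ for $i<n$ and is the quotient $A_x\to A_x/\Pos_x$ on $\pi_n$.
  The composite $q\eta:p^*Y\to j^*\overline X$ is an equivalence.
\end{lemma}

\begin{proof}
  \emph{Invariance of positivity:}
  The groups $\pi_n$ of the stalks form a local system $A$ of abelian groups on $\Tot(X)$.
  Consider the composite
  \[
    \Tot(Y)\times BC_2=\Tot(p^*Y)\to\Tot(j^*X)\to\Tot(X).
  \]
  The fibers of the first map are the spaces $K(\Pos_x,n-1)$, by Proposition~\ref{prop.core}.
  Those of the second map are spheres $S^{n-1}$.
  Since $n\geq2$, the composite is bijective on $\pi_0$ and surjective on $\pi_1$.
  Thus every subsystem of the pullback of $A$ comes from a unique subsystem of $A$.

  The pullback of $A$ is a local system of $C_2$-modules on $\Tot(Y)$, with involution $\tau$ by Proposition~\ref{prop.formula} (1).
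  The image of $a\mapsto a\,\tau(a)^{-1}$ is a subsystem.
  Its stalks are the groups $\Pos_x$, by Proposition~\ref{prop.core} (1).
  We obtain a subsystem $\Pos\subseteq A$.

  \emph{The quotient:}
  Let $X_{<n}$ be the stalkwise $(n-1)$-truncation of $X$.
  The map $\Tot(X)\to\Tot(X_{<n})$ has simply connected fibers $K(A_x,n)$.
  Hence $A$ and $\Pos$ descend along it, and it is classified by a $k$-invariant in $H^{n+1}(\Tot(X_{<n});A)$.
  Changing coefficients along $A\to A/\Pos$ defines $\overline X$ and $q$.
  By Lemma~\ref{lem.descent} (1), any map from $X$ to a local system of $n$-types which kills $\Pos$ factors through $q$, uniquely up to a contractible choice.
  Thus $q$ is canonical.

  Finally, $U_x\to A_x/\Pos_x$ is bijective, so $q\eta$ is an equivalence by Proposition~\ref{prop.core} (2).
\end{proof}

\begin{theorem}\label{thm.action}
  There is a local system $\calU$ on $BO$, unique up to a contractible choice, whose restriction to $Q$ is obtained by gluing $Y$ and $\overline X$ along $q\eta$.
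  Thus $O$ acts on $\calU(\calC)$.
  The restriction to $O(n-1)$ is the action given by the cobordism hypothesis for $\calC^u$.
  The restriction to $O(n)$ is the quotient, by the positive automorphisms, of the action on $\calC^{\simeq}$.
\end{theorem}

\begin{proof}
  The stalk is an $n$-type and $n\leq2n-1$.
  Apply Remark~\ref{rem.glue} with $X_1=\overline X$.
\end{proof}

\subsection{The classification}

By \eqref{eq.formula} and Remark~\ref{rem.glue}, the map $q$ induces a map $\Phi$ and a commutative square
\begin{equation}\label{eq.Phi}
\begin{tikzcd}
  \TFT^{\dag}(B;\calC)\ar[r]\ar[d,"\Phi"']&\TFT(B;\calC)\ar[d,"q"]\\
  \Gamma(B;\calU)\ar[r]&\Gamma(B_n;\overline X),
\end{tikzcd}
\end{equation}
natural in $B$.
On $B_{n-1}$, the section $\Phi(Z)$ records the values in $\calC^u$ of $Z$ on points.
We now determine the fibers of $\Phi$.

\begin{theorem}[The unitary cobordism hypothesis]\label{thm.main}
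  Let $B\to BO$ be a map.
  \begin{enumerate}
    \item If $n$ is odd, then $\Phi$ is an equivalence.
    \item If $n$ is even, then every $s\in\Gamma(B;\calU)$ determines a local system $\Pi_s$ on $B$ with stalks $\Pos_{s(b)}$, and $\Phi^{-1}(s)$ is the set of sections of a $\Pi_s$-torsor.
    The action of $\lambda\in H^0(B;\Pi_s)$ changes the underlying theory, as a lift of $s|_{B_n}$ along $q$, by the class
    \[
      \lambda\smile e\in H^n(B_n;\Pos),
    \]
    where $e$ is the twisted Euler class of the tautological bundle.
    \item If $n$ is even, then $\Phi$ is surjective when $B$ is simply connected, and also when $\calC$ is a $C^*$-$n$-category and the fundamental groups of $B$ are finite.
  \end{enumerate}
\end{theorem}

\begin{proof}
  \emph{The fiber as a space of sections:}
  Fix $s$.
  For $c\in\widehat B_n$, let $G(c)$ be the fiber of $q$ over $s(c)$.
  It is a space $K(\Pos_x,n)$.
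  Its groups $\pi_n$ form a local system on $\widehat B_n$, which we again call $\Pos$.
  The restriction of $s$ to $B_{n-1}$ is a section of $Y$.
  Applying $\eta$ gives a section $g$ of $G$ on $B_{n-1}\times BC_2$.
  Comparison of \eqref{eq.formula} with Remark~\ref{rem.glue} identifies $\Phi^{-1}(s)$ with the fiber over $g$ of
  \[
    \Gamma(\widehat B_n;G)\to\Gamma(B_{n-1}\times BC_2;G).
  \]

  The map $B_{n-1}\times BC_2\to\widehat B_n$ is the sphere bundle of $N:=\Hom(L,V)$.
  Therefore $\Phi^{-1}(s)\simeq\Gamma(\widehat B_n;T)$, where $T(c)$ is the space of extensions of $g:S(N_c)\to G(c)$ over the disk $D(N_c)$.
  Since $N$ has rank $n$, the space $T(c)$ is nonempty and discrete.
  It is a torsor under
  \[
    \Pi_s(c):=H^n(D(N_c),S(N_c);\Pos)=\Pos\otimes\ori(N_c),
  \]
  where $\ori$ denotes the integral orientation system.

  \emph{The sign:}
  The map $\widehat B_n\to B\times BC_2$ has the simply connected fiber $F_n$.
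  By Lemma~\ref{lem.descent} (2), the systems $T$ and $\Pi_s$ descend along it.
  We regard them as local systems on $B$ with a $C_2$-action, so that
  \[
    \Phi^{-1}(s)\simeq\Gamma(B;T^{C_2}).
  \]
  The action on $\Pi_s$ can be computed on $\{b\}\times BC_2$ for $b\in B_{n-1}$.
  There $g$ is the homotopy fixed point of $\calC^{\simeq}$ defined by an object of $\calU(\calC)$.
  Thus $C_2$ acts on $\Pos$ by $\tau$, which is inversion.
  Moreover, $N=\Hom(L,W\oplus L)$ is the representation $\sigma^{n-1}\oplus\bbR$, so $C_2$ acts on $\ori(N)$ by $(-1)^{n-1}$.
  In additive notation, the action on $\Pi_s$ is therefore multiplication by $(-1)^n$.
  Choose an origin in a stalk of $T$.
  The involution of that stalk has the form
  \[
    t\mapsto(-1)^nt+v.
  \]

  (1)
  If $n$ is odd, the fixed points are the solutions of $2t=v$.
  There is exactly one, by Proposition~\ref{prop.core} (1).
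  Hence every fiber of $\Phi$ is contractible.

  (2)
  If $n$ is even, involutivity gives $2v=0$, so $v=0$.
  Hence $T^{C_2}=T$ is a $\Pi_s$-torsor on $B$.
  The Thom isomorphism identifies $H^0(B;\Pi_s)$ with $H^n(\widehat B_n,B_{n-1}\times BC_2;\Pos)$.
  It sends the difference of two sections of $T$ to the relative difference class of the corresponding sections of $G$.
  The Thom class of $N$ restricts to $e$ on $B_n$, which gives the formula.

  (3)
  A torsor on a simply connected space has a section.
  In a $C^*$-$n$-category, the groups $\Pos_x$ are uniquely divisible.
  A finite group of affine transformations then has a fixed point, obtained by averaging an orbit.
\end{proof}

We call the elements $\lambda$ in (2) \emph{positive Euler counterterms}.

\begin{corollary}\label{cor.framed}
  Every symmetric monoidal functor $\Bord_n^{\mathrm{fr}}\to\calC$ extends to a reflection positive stably framed theory.
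  Up to equivalence, this theory is unique if $n$ is odd, and unique up to a positive Euler counterterm if $n$ is even.
\end{corollary}

\begin{proof}
  Equivalence classes of framed theories are the elements of $\pi_0\calC^{\simeq}=\pi_0\calU(\calC)$, by Theorem~\ref{thm.CH} and Proposition~\ref{prop.core}.
  Apply Theorem~\ref{thm.main} with $B$ a point.
\end{proof}

\section{Comparisons with ordinary field theories}\label{sec.comparison}

In this section, we study the forgetful map in \eqref{eq.Phi}.
The fiber of $B_n\to B$ is $(n-1)$-connected and $\calU(\calC)$ is an $n$-type.
By Lemma~\ref{lem.descent} (1), the bottom map of \eqref{eq.Phi} is therefore an inclusion of components, and its image is cut out by a condition on $\pi_nF_n$.
These two facts give the two parts of Theorem C.

\subsection{Uniqueness of reflection positive structures}

The only possible ambiguity is an Euler counterterm, and we show that the underlying theory detects it.

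\begin{theorem}\label{thm.unique}
  The map $\pi_0\TFT^{\dag}(B;\calC)\to\pi_0\TFT(B;\calC)$ is injective.
\end{theorem}

\begin{proof}
  Let $Z_1,Z_2$ be reflection positive, and let $\gamma$ be a path between their underlying theories.
  The path $q\gamma$ lifts to a path from $\Phi(Z_1)$ to $\Phi(Z_2)$ in $\Gamma(B;\calU)$.
  Transport $Z_1$ along it.
  We may then assume that $Z_1$ and $Z_2$ lie in one fiber $\Phi^{-1}(s)$, and that their underlying theories are homotopic as lifts of $s|_{B_n}$.
  If $n$ is odd, this fiber is contractible.

  If $n$ is even, $Z_1$ and $Z_2$ differ by some $\lambda$ with $\lambda\smile e=0$, by Theorem~\ref{thm.main} (2).
  For $b\in B$, restrict this equation to $S^n\subseteq F_n$ in the fiber of $B_n\to B$ over $b$.
  The tautological bundle restricts to $TS^n$, whose Euler number is $2$.
  Hence $\lambda(b)^2=1$ in $\Pos_{s(b)}$, and so $\lambda(b)=1$.
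\end{proof}

\subsection{The sphere criterion}

We give $S^n$ the stable framing determined by its outward normal in $\bbR^{n+1}$.
Its Gauss map is the generator of $\pi_nF_n$.
A base point of $B$, lying over that of $BO$, makes it a $B$-manifold.
We first show that it is a double.

\begin{definition}
  The \emph{scalars} of $\calC$ are the endomorphisms of the identity $(n-1)$-morphism of the unit $\one$.
  An object $x$ is \emph{simple} if tensoring with $x$ is a bijection $A_{\one}\to A_x$.
  A theory is \emph{simple} if all its values on points are simple.
\end{definition}

In a $C^*$-$n$-category with scalars $\bbC$, an object is simple precisely when its identity $(n-1)$-morphism has endomorphism algebra $\bbC$.

\begin{lemma}\label{lem.double}
  Let $Z$ be a reflection positive stably framed theory, and let $D:\varnothing\to S^{n-1}$ be a hemisphere of $S^n$.
  Then:
  \begin{enumerate}
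    \item $Z(S^n)=Z(D)^{\dag}Z(D)$;
    \item if $\calC$ is a $C^*$-$n$-category with scalars $\bbC$ and the value $x$ of $Z$ on the point is simple, then $Z(S^n)>0$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  (1)
  We claim that the equivariant map $F_{n-1}\to F_n$ of Definition~\ref{def.TFT} is the colimit of the inclusions of fixed points
  \begin{equation}\label{eq.stiefel}
    \Emb(\bbR^m,E_m)\subseteq\Emb(\bbR^m,E_m\oplus\sigma),
  \end{equation}
  where the bundles $W$ and $V$ are the orthogonal complements of the images.

  By definition, its Borel construction is the colimit of the right map of \eqref{eq.span}.
  Send $(f,L)\in R_m$ to $f\oplus(-\id_L)\in\Emb(\bbR^m,E_m\oplus L)$.
  This map preserves $V$.
  On the fiber over $L$, it is the stabilization $O(n-1+m)/O(n)\to O(n+m)/O(n)$.
  It is therefore an equivalence in the colimit.
  For $f\in\Emb(\bbR^m,E_m)$, rotate the plane $f(L)\oplus L$ through a right angle, so that $-\ell$ moves to $f(\ell)$ and $f(\ell)$ moves to $\ell$ for $\ell\in L$.
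  This is a homotopy from $f|_{L^{\perp}}\oplus(-\id_L)$ to $f$, and it carries the splitting $V=W\oplus f(L)$ to $V=W\oplus L$.
  The claim follows.

  For $m=1$, the inclusion \eqref{eq.stiefel} is that of the equator in $S^n=S(\bbR^n\oplus\sigma)$, with $V=TS^n$.
  Thus the stably framed sphere is invariant under the involution of $\Bord_n^{*,\dag}$, and its equator comes from $\Bord_{n-1}^{F_{n-1}}$.
  Making it cylindrical near the equator gives $S^n=D^{\dag}\circ D$.

  (2)
  By (1), it suffices to show that $Z(D)\neq0$.
  The identity $n$-morphism of the point is an $n$-cube.
  A stable framing of a disk is determined up to homotopy by its orientation, so $D$ embeds in the interior of this cube compatibly with stable framings.
  Cutting it out factors the identity through $\id\otimes D$.
  If $Z(D)=0$, bilinearity makes the identity $n$-morphism of $x$ zero.
  This contradicts simplicity.
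\end{proof}

\begin{notation}
  Let $V$ be a bundle of rank $n$ on $S$.
  The groupoid completion of $\Bord_n^S$ is the infinite loop space of the Thom spectrum $S^{\bbR^n-V}$, and closed manifolds map to their Pontryagin--Thom classes \cite{GMTW09,SP17}.
  For a subgroup $\Lambda\subseteq A_{\one}$, the Thom isomorphism therefore classifies theories with values in $K(\Lambda,n)$ by classes $\alpha\in H^n(S;\Lambda\otimes\ori V)$.
  The value on a closed $n$-manifold $M$ is $\langle\alpha,[M]\rangle$.
  The canonical functor $K(\Lambda,n)\to\calC$ allows us to form $\alpha\otimes Z$ for any $Z:\Bord_n^S\to\calC$.
\end{notation}

\begin{lemma}\label{lem.twist}
  Let $Z,Z':\Bord_n^S\to\calC$ be theories, with $Z$ simple.
  Then:
  \begin{enumerate}
    \item their images in $\Gamma(S;X_{<n})$ are equivalent if and only if $Z'\simeq\alpha\otimes Z$ for a class $\alpha$ with coefficients in $A_{\one}$;
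    \item $qZ\simeq qZ'$ if and only if $Z'\simeq\alpha\otimes Z$ for a class $\alpha$ with coefficients in $\Pos_{\one}$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  Let $(\Lambda,X_1)$ be $(A_{\one},X_{<n})$ or $(\Pos_{\one},\overline X)$.
  Let $I$ be the local system on $S$ whose sections are the theories with values in $K(\Lambda,n)$.
  Tensoring with $Z$ defines a map $I\to X$.
  Its composite with $X\to X_1$ is zero on $\pi_n$.
  By Lemma~\ref{lem.descent} (1), this composite factors through the section defined by $Z$.
  Hence $I$ maps to the fiber of $X\to X_1$ over that section.
  On $\pi_n$, this map is $A_{\one}\to A_x$ or $\Pos_{\one}\to\Pos_x$, so it is an equivalence by simplicity.
  Now take sections.
\end{proof}

\begin{proposition}\label{prop.obstruction}
  Let $B$ be connected and pointed, and let $Z\in\TFT(B;\calC)$ be simple.
  There are a reflection positive stably framed theory $Z'$, with the same value on the point as $Z$, and an element $a\in A_{\one}$ such that:
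  \begin{enumerate}
    \item $Z(S^n)=a\,Z'(S^n)$, and $a^2=1$ if $n$ is odd;
    \item if $a$ is positive, then $qZ$ is the restriction of an element of $\Gamma(B;\calU)$.
  \end{enumerate}
\end{proposition}

\begin{proof}
  (1)
  Let $Z_0$ be the restriction of $Z$ to stably framed manifolds, and choose $Z'$ by Corollary~\ref{cor.framed}.
  The local system $X_{<n}$ is pulled back from $BO$, so it is constant on $F_n$.
  By Lemma~\ref{lem.descent} (2), its sections on $F_n$ are determined by their value at the base point.
  Lemma~\ref{lem.twist} (1) therefore gives $Z_0\simeq\alpha\otimes Z'$ with
  \[
    \alpha\in H^n(F_n;A_{\one})=\Hom(\pi_nF_n,A_{\one}).
  \]
  Let $a$ be the value of $\alpha$ on the generator $S^n$, which has order two when $n$ is odd.

  (2)
  If $a$ is positive, then $\alpha$ has coefficients in $\Pos_{\one}$, so $qZ_0\simeq qZ'$ by Lemma~\ref{lem.twist} (2).
  The map $qZ':F_n\to\calU(\calC)$ is constant, by \eqref{eq.Phi} for a point.
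  Thus $qZ$ is zero on $\pi_n$ of one fiber of $B_n\to B$, and hence of every fiber.
  Apply Lemma~\ref{lem.descent} (1).
\end{proof}

\begin{theorem}[The sphere criterion]\label{thm.sphere}
  Let $\calC$ be a $C^*$-$n$-category with duals and with scalars $\bbC$.
  Let $B$ be connected, with $\pi_1B$ finite if $n$ is even, and let $Z\in\TFT(B;\calC)$ be simple.
  Then $Z(S^n)$ is nonzero, and it is real if $n$ is odd.
  The following are equivalent:
  \begin{enumerate}
    \item $Z(S^n)>0$;
    \item $Z\simeq\exp(c)\otimes Z^+$ for a reflection positive theory $Z^+$ and a class $c\in H^n(B_n;\bbR\otimes\ori V)$.
  \end{enumerate}
\end{theorem}

\begin{proof}
  Take $Z'$ and $a\in\bbC^{\times}$ as in Proposition~\ref{prop.obstruction}.
  Lemma~\ref{lem.double} gives $Z'(S^n)>0$, which proves the first assertion.

  (1) $\Rightarrow$ (2):
  We have $a>0$, so $qZ$ is the restriction of some $s\in\Gamma(B;\calU)$.
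  By Theorem~\ref{thm.main}, there is a reflection positive $Z^+$ with $\Phi(Z^+)\simeq s$.
  Then $qZ^+\simeq qZ$, and Lemma~\ref{lem.twist} (2) applies with $\Pos_{\one}=\exp(\bbR)$.

  (2) $\Rightarrow$ (1):
  Both factors are positive on $S^n$, the second by Lemma~\ref{lem.double}.
\end{proof}

\begin{corollary}
  In Theorem~\ref{thm.sphere}, suppose that $n$ is odd and that $B_n$ is the classifying space of a compact Lie group, as for unoriented, oriented, spin and pin manifolds.
  Then $Z$ is reflection positive if and only if $Z(S^n)>0$, and the reflection positive theory is unique up to equivalence.
\end{corollary}

\begin{proof}
  The group $H^n(B_n;\bbR\otimes\ori V)$ injects into the cohomology of the classifying space of the identity component, which vanishes in odd degrees.
  Uniqueness is Theorem~\ref{thm.unique}.
\end{proof}

\begin{example}
  We check our definitions against the invertible case.
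  Let $I_{U(1)}$ be the spectrum representing $\Hom(\pi_0(-),U(1))$.
  Let $\calC=\calC^u=\Omega^{\infty}\Sigma^nI_{U(1)}$, with the trivial involution, and let $B$ be connected.
  Every $n$-morphism is unitary, so $\calC$ is polar, $\Pos$ is trivial, and $\Phi$ and $q$ are equivalences.
  Ordinary theories are classified by characters of $\pi_n(B_n^{\bbR^n-V})$.
  By Lemma~\ref{lem.double} (1) and Proposition~\ref{prop.obstruction}, the reflection positive ones are those which are trivial on $S^n$.
  The quotient of this group by the class of $S^n$ is the tangential bordism group $\Omega_n^B$, by the cofiber sequence of \cite[\S3]{GMTW09}.
  Hence $\pi_0\TFT^{\dag}(B;\calC)\cong\Hom(\Omega_n^B,U(1))$, in agreement with \cite{FH21,Yon19}.
\end{example}

\section{Higher spin and statistics}\label{sec.spin}

In this section, we apply the classification to the dimensional reductions of a reflection positive theory.
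The case of codimension one is the ordinary spin--statistics theorem, for which we refer to \cite{Ste24}.

\subsection{The two actions}

One action is defined by the geometry of the manifold, and the other depends only on the target.

\begin{construction}
  Let $M$ be a closed manifold of dimension $k\leq n-2$, and put $d:=n-k$.
  \begin{itemize}
    \item Let $B^M$ be the space of pairs consisting of $\zeta\in BO$ and a lift to $B$ of $TM\oplus\zeta:M\to BO$.
    The fiber of $B^M\to BO$ is the space $\Str_B(M)$ of $B$-structures on $M$.
    This defines the \emph{spin action} of $O$ on $\Str_B(M)$; compare \cite{KMS24}, where $\zeta$ is subtracted.
    \item Let $\Omega^k\calC$ be the $k$-fold iterated endomorphism category of the unit, with $(\Omega^k\calC)^u:=\Omega^k(\calC^u)$.
    Its categories of $(d-1)$-morphisms are among the $\calC(a,b)$, so it is a polar dagger $d$-category.
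    For $k\geq1$, adjoints of $k$-morphisms of $\calC$ provide duals of its objects, so it has duals.
    Since $d\geq2$, Theorem~\ref{thm.action} defines the \emph{statistics action} of $O$ on $\calU(\Omega^k\calC)$.
  \end{itemize}
\end{construction}

\begin{theorem}[Higher spin--statistics]\label{thm.spin}
  For every $Z\in\TFT^{\dag}(B;\calC)$, the map
  \[
    \Str_B(M)\to\calU(\Omega^k\calC):\vartheta\mapsto Z(M,\vartheta)
  \]
  refines to an $O$-equivariant map from the spin action to the statistics action.
\end{theorem}

\begin{proof}
  Direct sum with $TM$ maps the product of $M$ and the reflection square for $d$ to the reflection square for $n$.
  The evaluation map $M\times B^M\to B$ covers its component $M\times BO\to BO$.
  Taking pullbacks, we obtain maps
  \[
    M\times B^M_{d-1}\to B_{n-1}
    \quad\text{and}\quad
    M\times\widehat{B^M}_d\to\widehat B_n
  \]
  which are compatible with the squares of Definition~\ref{def.TFT}.

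  Embed $M$ in $\bbR^{\infty}\times\bbR^k$, between two fixed intervals in each of the $k$ directions.
  Send a bordism $N$ to $M\times N$, using the first $k$ coordinates for $M$ and the displayed maps for the tangential structure.
  This operation commutes strictly with the $\Gamma$-structure, with reflection in the last coordinate, and with $\mathrm{cyl}$.
  It therefore defines a dagger functor
  \[
    \Bord_d^{B^M,\dag}\to\Omega^k\Bord_n^{B,\dag}.
  \]
  Its composite with $\Omega^kZ$ is a reflection positive $d$-dimensional theory $Z_M$.
  The section $\Phi(Z_M)\in\Gamma(B^M;\calU(\Omega^k\calC))$ is the same as an $O$-equivariant map $\Str_B(M)\to\calU(\Omega^k\calC)$.
  It sends $\vartheta$ to the value of $Z_M$ on the point with structure $\vartheta$, which is $Z(M,\vartheta)$.
\end{proof}

\end{document}
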